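\documentclass[11pt, reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage,hyperref}
\numberwithin{equation}{section}

\newcommand{\B}{\mathbb{B}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\M}{\mathcal{N}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pd}{\partial}
\newcommand{\mb}{\mathbf}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\rg}{rg}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]

\title{Universality of self-similar blowup for wave maps in three dimensions}
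\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider wave maps from $(1+3)$-dimensional Minkowski space into the $n$-sphere, for data of any size and with no symmetry. For $n=3$ and generic smooth data, we prove that every self-similar singularity that is approached at a power rate has the explicit profile of Shatah, Turok and Spergel, up to symmetries. The rate is needed only for profiles of degree two. For $n\neq3$, generic data produce no self-similar singularities at all. These results hold although, for $n\geq3$, self-similar solutions exist in families of arbitrarily large dimension. The main tool applies to every closed target. It bounds the number of instabilities of a self-similar solution from below by the Morse index of a harmonic two-sphere.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\noindent A stability theorem for a blowup solution describes one open set of initial data. It does not say how many other kinds of blowup compete with the given one. For wave maps from $\R^{1,3}$ to $\S^3$, a basic energy-supercritical model, the expected answer is none. On the basis of simulations in corotational symmetry, Bizo\'n, Chmaj and Tabor \cite{BCT} conjectured that blowup is \emph{universal}. Their conjecture makes two assertions: generic singularities are self-similar, and the profile of a generic self-similar singularity is always that of one explicit solution $U_*$. Donninger and Moscatelli \cite{DM} recently proved that $U_*$ is stable under perturbations without symmetry. In this paper we take up the second assertion, also without symmetry. This is not a perturbative question. One has to show that \emph{every} other self-similar solution is unstable, and these solutions are neither explicit nor classified.

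Let $\M\subseteq\R^m$ be a closed Riemannian manifold, isometrically embedded. A map $U$ from a region of $\R^{1,3}$ to $\M$ is a wave map if
\begin{align}\label{wm}
 D^\mu\pd_\mu U=0,
\end{align}
where $D$ is the covariant derivative along $U$. For $\M=\S^n$ this reads $\pd^\mu\pd_\mu U+(\pd^\mu U\cdot\pd_\mu U)U=0$. For $n=3$ it has the solution \cite{Sha,TS}
\begin{align*}
 U_*(t,x)=V_*\Big(\frac{x}{1-t}\Big),\qquad V_*(\xi)=\frac{(2\xi,\,1-|\xi|^2)}{1+|\xi|^2}.
\end{align*}
We take initial data $p=(U(0,\cdot),\pd_0U(0,\cdot))$ in $\X:=C^\infty(\R^3,T\M)$, with the topology of locally uniform convergence of all derivatives. This space is separable and completely metrizable, so residual subsets are dense. We write $\B$ for the open unit ball of $\R^3$ and
\begin{align*}
 \mathcal C_{T,X}:=\{(t,x):0\leq t<T,\ |x-X|\leq T-t\}.
\end{align*}

\begin{defin}\label{def sing}
A point $(T,X)\in(0,\infty)\times\R^3$ is a \emph{self-similar singularity} of $p\in\X$ with profile $V$ if the wave map $U$ with data $p$ is smooth in $\mathcal C_{T,X}$, the map $V:\B\to\M$ is not constant, and
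\begin{align}\label{type I}
 \sup_{\mathcal C_{T,X}}(T-t)|\pd U(t,x)|<\infty,\qquad
 \lim_{t\nearrow T}\|U(t,X+(T-t)\,\cdot\,)-V\|_{L^2(\B)}=0.
\end{align}
It has a \emph{power rate} if the last norm is $O((T-t)^\eps)$ for some $\eps>0$.
\end{defin}

We will see that $V$ is automatically smooth on $\overline\B$ and that its \emph{trace} $\varphi:=V|_{\S^2}$ is a nonconstant harmonic map. If $\M=\S^n$, then $\frac1{8\pi}\int_{\S^2}|d\varphi|^2$ is a positive integer, which we call the \emph{degree} of $V$. Two profiles are \emph{equivalent} if they differ by a Lorentz transformation and an isometry of the target. Our main result is the following.

\begin{thm}\label{main}
Let $\M=\S^n$ with $n\geq2$. There is a residual set $\mathcal G\subseteq\X$ such that the following holds for every $p\in\mathcal G$.
\begin{enumerate}[(i)]
 \item If $n=3$, then the profile of every self-similar singularity of $p$ that has a power rate is equivalent to $V_*$. The same is true without a rate, unless the profile has degree two.
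 \item If $n\neq3$, then $p$ has no self-similar singularity.
\end{enumerate}
\end{thm}

The mechanism behind this does not depend on the target.

\begin{thm}\label{general}
For every closed $\M$ there is a residual set $\mathcal G\subseteq\X$ with the following property. At each self-similar singularity of $p\in\mathcal G$, the trace of the profile is a nonconstant, null-homotopic harmonic sphere of Morse index at most three. If the singularity has a power rate, then the index is at most one.
\end{thm}

Finally, there are many profiles to be excluded.

\begin{thm}\label{existence}
Let $n\geq3$. For every harmonic map $\varphi:\S^2\to\S^n$ there is a $V\in C^\infty(\overline\B,\S^n)$ with trace $\varphi$ such that $V(\frac x{1-t})$ is a wave map in $\mathcal C_{1,0}$.
\end{thm}

We comment on the scope of these statements.
\begin{itemize}
 \item By \cite[Theorem 1.1]{DM}, a nonempty open set of data in $\X$ has a self-similar singularity with a power rate and a profile equivalent to $V_*$. Thus, for $\M=\S^3$, exactly one profile occurs in this way for generic data. Our proofs do not use the stability of $U_*$.
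 \item Rational maps of degree $\ell$ from $\S^2$ to an equator of $\S^3$ depend on $4\ell+2$ real parameters, whereas the symmetry group acting on profiles has dimension $12$. By Theorem~\ref{existence}, inequivalent profiles therefore come in families of arbitrarily large dimension. Those of degree $\ell\geq2$ are not corotational.
 \item The set $\mathcal G$ is the same for all blowup points and all profiles. We only use compactly supported perturbations of the data, so the proof also applies to data that differ from a constant by an element of $\bigcap_kH^k(\R^3)$.
 \item We do not prove the first assertion of the conjecture. Singularities that violate \eqref{type I}, such as discretely self-similar ones or those of type II, are not covered. We also do not know whether the exception in degree two is necessary. It would disappear if every profile of degree two had an exponentially growing mode besides the translations. We prove that it has such a mode or else a Jordan block at the eigenvalue zero.
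\end{itemize}

\subsection{Related results}
Self-similar wave maps are harmonic maps on hyperbolic space, and in equivariant classes they have been constructed and studied from this point of view in \cite{Sha,CST,Ger}. Bizo\'n \cite{Biz} found a sequence of corotational profiles that starts with $V_*$. The computations in \cite{BCT} indicate that its $j$-th excited member has $j$ growing modes besides time translation. The corotational stability of $U_*$ was established in \cite{Don,DSA,CDX}. Without symmetry, mode stability is due to Weissenbacher, Koch and Donninger \cite{WKD} in three dimensions and to Donninger and Moscatelli \cite{DM2} in higher dimensions, and nonlinear stability is the result of \cite{DM}. Recent work also treats the region outside the backward lightcone \cite{KK}. These results concern either an ordinary differential equation or a neighborhood of a given solution. We know of no earlier result on the stability of a general profile without symmetry.

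Theorem~\ref{main} is modeled on the classification of stable shrinkers of mean curvature flow by Colding and Minicozzi \cite{CM}. There one has a monotone functional, a self-adjoint linearization and a maximum principle. None of these is available for Eq.~\eqref{wm}.

\subsection{Similarity coordinates}
For a wave map $U$ in $\mathcal C_{T,X}$ we set
\begin{align*}
 v(\tau,\xi):=U(T-Te^{-\tau},X+Te^{-\tau}\xi),\qquad(\tau,\xi)\in[0,\infty)\times\overline\B.
\end{align*}
With $a^{ij}:=\delta^{ij}-\xi^i\xi^j$ and $\Lambda:=\xi^j\pd_j$, Eq.~\eqref{wm} becomes
\begin{align}\label{sim}
 D_\tau\pd_\tau v+\pd_\tau v+2D_\Lambda\pd_\tau v=a^{ij}D_i\pd_jv-2\Lambda v.
\end{align}
From now on, a \emph{profile} is a nonconstant, $\tau$-independent solution $V\in C^\infty(\overline\B,\M)$ of Eq.~\eqref{sim}. Lemma~\ref{regularity} below shows that the maps $V$ in Definition~\ref{def sing} are of this kind. In polar coordinates $\xi=\rho\omega$ the profile equation is
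\begin{align}\label{polar}
 (1-\rho^2)\Big(D_\rho\pd_\rho V+\frac2\rho\pd_\rho V\Big)+\frac1{\rho^2}\tr_{\S^2}Dd\,[V(\rho\,\cdot)]=0.
\end{align}

\subsection{Symmetries}
A profile is the same as a wave map $V(\frac x{-t})$ on $\{t<0,\ |x|\leq-t\}$ that is homogeneous of degree zero. Hence the proper orthochronous Lorentz group acts on profiles. On $\overline\B$ its action is generated by the vector fields
\begin{align}\label{lorentz}
 Y_{b,c}(\xi):=b-(b\cdot\xi)\xi+c\times\xi,\qquad b,c\in\R^3.
\end{align}
They are tangent to $\S^2$, where they generate the M\"obius group. Isometries of $\M$ act by composition.

\subsection{Notation}
Repeated indices are summed, Greek ones from $0$ to $3$ with the Minkowski metric and Latin ones from $1$ to $3$. The metric of $\M$ is $\langle\cdot,\cdot\rangle$. Its curvature tensor $R$ has the sign for which $R(x,y)z=\langle y,z\rangle x-\langle x,z\rangle y$ on $\S^n$. For a harmonic map $\varphi:\S^2\to\M$, the Jacobi operator is
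\begin{align*}
 J_\varphi f:=-\tr D^2f-\tr R(f,d\varphi)d\varphi,
\end{align*}
and the Morse index $\ind\varphi$ is the number of its negative eigenvalues, counted with multiplicity. If $\varphi$ is not constant, then it is weakly conformal and $d\varphi$ has finitely many zeros \cite{SaU}.

Given a profile $V$, we fix a smooth orthonormal frame of $V^*T\M$ over $\overline\B$ and identify sections with vector-valued functions. Boldface letters denote pairs of sections and operators on such pairs. We put $\Hil^k:=H^k(\B)\times H^{k-1}(\B)$, with norm $\|\cdot\|_k$. All spaces are real and are complexified when we speak of spectra. We write $A\lesssim B$ if $A\leq CB$ with a constant that depends only on quantities already fixed.

\subsection{Outline of the proof}
Translations of the blowup point give every profile four growing modes. Our task is to find a fifth instability.
\begin{itemize}
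 \item The mode equation $\LL_\lambda f=0$ is not a self-adjoint eigenvalue problem. For each fixed real $\lambda>0$, however, $\LL_\lambda$ is symmetric with respect to the weight $(1-|\xi|^2)^{\lambda-1}$. Weights of this form are familiar from the work of Merle and Zaag \cite{MZ}. Each negative direction of the associated form $Q_\lambda$ produces a mode with a growth rate larger than $\lambda$.
 \item As $\lambda\searrow0$, the weight concentrates on $\S^2$ and the leading part of $Q_\lambda$ is the index form of the trace. This gives $\ind\varphi$ growing modes. The dimension enters here, since in $d$ space dimensions the weight concentrates at $\lambda=\frac{d-3}2$. The phenomenon is akin to the appearance of conformally invariant boundary operators in scattering theory \cite{GZ} and, for harmonic maps, in \cite{Ber}.
 \item The next term of $Q_\lambda$ is a quadratic form $q$ on the neutral modes. On the six modes generated by the Lorentz group, the complex structure of $\mathfrak{so}(1,3)$ reverses the sign of $q$. Hence $q$ has three nonpositive directions. Negative directions give further growing modes. Null vectors give Jordan blocks, by means of conservation laws on the lightcone that resemble those of Aretakis \cite{Are}. The resulting count is $\ind\varphi+3$, which equals four for $V_*$.
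 \item For spheres, known index bounds leave only profiles of degree one. A stable profile of degree one inherits the symmetry of its trace, and an ODE argument identifies it with $V_*$.
 \item Solutions that converge to a profile with five instabilities lie in a Lipschitz set of codimension five. The blowup point supplies only four parameters, so the corresponding data form a meager set.
\end{itemize}

\section{Linear instability}
Throughout this section, $V$ is a profile with trace $\varphi$.

\subsection{Mode solutions}
The linearization of Eq.~\eqref{sim} at $V$ is
\begin{align}\label{lin}
 \pd_\tau^2u+\mathcal B\pd_\tau u=\LL_0u,
\end{align}
where
\begin{align*}
 \mathcal Bf:=2D_\Lambda f+f,\qquad
 \LL_0f:=a^{ij}D_iD_jf-2D_\Lambda f+a^{ij}R(f,\pd_iV)\pd_jV.
\end{align*}
Thus $e^{\lambda\tau}f$ is a solution if and only if $f$ is annihilated by
\begin{align*}
 \LL_\lambda:=\LL_0-\lambda\mathcal B-\lambda^2.
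\end{align*}
For real $\lambda$, let $Z_\lambda$ be the kernel of $\LL_\lambda$ on sections that are smooth on $\overline\B$. Its elements correspond to Jacobi fields along $V(\frac x{-t})$ that are homogeneous of degree $-\lambda$. In particular,
\begin{align*}
 \nu(V):=\sum_{\lambda>0}\dim Z_\lambda
\end{align*}
takes the same value for equivalent profiles. As in Eq.~\eqref{polar}, the radial derivatives in $\LL_0$ carry the factor $1-\rho^2$. Therefore
\begin{align}\label{bdry}
 (\LL_0f)|_{\S^2}=-J_\varphi(f|_{\S^2}).
\end{align}

\begin{lem}\label{basic}
\begin{enumerate}[(i)]
 \item The trace $\varphi$ is harmonic, null-homotopic and not constant.
 \item The sections $\Lambda V,\pd_1V,\pd_2V,\pd_3V$ are linearly independent elements of $Z_1$. In particular, $\nu(V)\geq4$.
 \item If $f\in Z_0$ vanishes on $\S^2$, then $(1-|\xi|^2)^{-1}f\in Z_2$.
\end{enumerate}
\end{lem}

\begin{proof}
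(i) Eq.~\eqref{polar} at $\rho=1$ says that $\varphi$ is harmonic, and $V$ is a null-homotopy. The energy of $V(\frac x{-t})$ in the ball $\{|x|\leq-t\}$ is proportional to $-t$. Equating its rate of decrease with the flux through the cone gives
\begin{align*}
 \int_\B\big(|\nabla V|^2+|\Lambda V|^2\big)=\int_{\S^2}|d\varphi|^2.
\end{align*}
Since $V$ is not constant, neither is $\varphi$.

(ii) These sections arise by differentiating $V(\frac x{-t})$ with respect to $t$ and $x$, so they belong to $Z_1$. Suppose that $YV=0$, where $Y=b+b_0\xi$ and $(b_0,b)\neq0$. If $Y$ vanishes at a point of $\overline\B$, then $V$ is constant on all segments issuing from that point, which is impossible. Otherwise $|b|>|b_0|$, and $Y$ is nonzero and tangent to $\S^2$ along the circle $\{b\cdot\omega=-b_0\}$. By conformality, $d\varphi$ vanishes on this circle. This contradicts (i).

(iii) The quotient $g$ is smooth on $\overline\B$, and the product rule gives $\LL_0[(1-|\xi|^2)g]=(1-|\xi|^2)\LL_2g$.
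\end{proof}

\subsection{First order formulation}
A map $v$ close to $V$ can be written as $v=\exp_Vu$. In terms of $\mb u=(u,\pd_\tau u)$, Eq.~\eqref{sim} takes the form
\begin{align}\label{first order}
 \pd_\tau\mb u=\mb L\mb u+\mb N(\mb u),\qquad\mb L(f,g):=(g,\LL_0f-\mathcal Bg).
\end{align}
Since the equation is semilinear, $\mb N(f,g)=(0,N(\xi,f,\nabla f,g))$, where $N$ is smooth for small $|f|$ and vanishes to second order at $(f,\nabla f,g)=0$. For $k\geq3$, the space $H^{k-1}(\B)$ is an algebra. Hence $\mb N$ is a smooth map from a neighborhood of $0$ in $\Hil^k$ to $\Hil^k$, with $\mb N(0)=0$ and $\mb N'(0)=0$.

The next proposition uses that a large number of derivatives makes the flow dissipative up to lower order terms. We take this idea from \cite{DM}, see also \cite{MRRS}.

\begin{prop}\label{semigroup}
There is a $k_0(V)\geq3$ such that the following holds for $k\geq k_0(V)$. The closure of $\mb L$, defined on smooth pairs, generates a strongly continuous semigroup $\mb S(\tau)$ on $\Hil^k$. Its spectrum in $\{\Real\lambda\geq0\}$ consists of finitely many isolated eigenvalues of finite algebraic multiplicity. The range of the associated Riesz projection $\mb P$ consists of smooth pairs and does not depend on $k$. Moreover, $\|\mb S(\tau)(\mb I-\mb P)\|\lesssim e^{-\eps_0\tau}$ for some $\eps_0>0$.
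\end{prop}

\begin{proof}
In the variables $(u_1,u_2)=(f,g+\Lambda f)$, the operator $\mb L$ is the sum of the free generator
\begin{align*}
 (u_1,u_2)\mapsto(u_2-\Lambda u_1,\ \Delta u_1-\Lambda u_2-u_2)
\end{align*}
and a bounded operator $(u_1,u_2)\mapsto(0,Mu_1+M^j\pd_ju_1+M'u_2)$ with smooth matrix coefficients. The closure of the free generator generates a semigroup on $\Hil^k$ for all $k\geq1$ \cite[Proposition 2.1]{DM}, and hence so does that of $\mb L$. Put
\begin{align*}
 [\mb u]_k^2:=\sum_{|\alpha|=k-1}\int_\B\big(|\nabla\pd^\alpha u_1|^2+|\pd^\alpha u_2|^2\big).
\end{align*}
Commuting $\pd^\alpha$ with the free generator produces the term $-|\alpha|\pd^\alpha$, and the energy flux through $\S^2$ has a good sign. By the Leibniz rule, solutions of the linear equation therefore satisfy
\begin{align*}
 \tfrac12\tfrac d{d\tau}[\mb u]_k^2\leq\big(\tfrac32-k+C\big)[\mb u]_k^2+C_k[\mb u]_k\|\mb u\|_{k-1}.
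\end{align*}
Here $C$ depends only on the suprema of $M^j$ and $M'$, and not on $k$. For $k\geq C+3$ we obtain
\begin{align*}
 \|\mb S(\tau)\mb f\|_k\leq C_k'e^{-\tau}\|\mb f\|_k+C_{k,\tau}\|\mb f\|_{k-1}.
\end{align*}
Fix $\tau$ with $C_k'e^{-\tau}\leq\frac14$. The embedding $\Hil^k\subseteq\Hil^{k-1}$ is compact, so $\mb S(\tau)$ has norm at most $\frac12$ on a closed subspace of finite codimension. The semigroup is thus quasi-compact, and the statements on the spectrum and on the decay are \cite[Theorem V.3.7]{EN}.

Write $\mb P_k$ for the projection on $\Hil^k$ and let $\mb f\in\Hil^{k+1}$. Then $\mb P_{k+1}\mb f\in\rg\mb P_k$. The orbit of $\mb f-\mb P_{k+1}\mb f$ tends to zero, which no nonzero orbit in $\rg\mb P_k$ does. Hence $\mb P_k\mb f=\mb P_{k+1}\mb f$. By density, the two finite-dimensional ranges coincide.
\end{proof}

Let $\mb P^+$ be the Riesz projection for the spectrum in $\{\Real\lambda>0\}$. We measure the instability of $V$ by
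\begin{align*}
 \iota^+(V):=\dim\rg\mb P^+,\qquad\iota(V):=\dim\rg\mb P-\dim\ker\mb L.
\end{align*}
By Proposition~\ref{semigroup}, $\ker\mb L=Z_0\times\{0\}$, and $\rg\mb L$ is closed and has codimension $\dim Z_0$. Each $f\in Z_\lambda$ gives the eigenvector $(f,\lambda f)$. Since $\ker\mb L^2/\ker\mb L$ is isomorphic to $\ker\mb L\cap\rg\mb L$, we have
\begin{align}\label{counts}
 \iota^+(V)\geq\nu(V),\qquad\iota(V)\geq\nu(V)+\dim(\ker\mb L\cap\rg\mb L).
\end{align}

\subsection{A family of symmetric problems}
For $\lambda>0$, the weight $w_\lambda:=(1-|\xi|^2)^{\lambda-1}$ is integrable on $\B$ and satisfies
\begin{align*}
 \pd_i(w_\lambda a^{ij})=-2(\lambda+1)\xi^jw_\lambda,\qquad w_\lambda a^{ij}\xi_i=(1-|\xi|^2)^\lambda\xi^j.
\end{align*}
We may therefore integrate by parts without boundary terms. For smooth sections $f,g$ this gives
\begin{align}\label{Q}
 Q_\lambda(f,g)&:=-\int_\B\langle\LL_\lambda f,g\rangle w_\lambda\\
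 &=\int_\B\Big(a^{ij}\langle D_if,D_jg\rangle+\lambda(\lambda+1)\langle f,g\rangle-a^{ij}\langle R(f,\pd_iV)\pd_jV,g\rangle\Big)w_\lambda.\notag
\end{align}
In particular, $Q_\lambda$ is symmetric. The following lemma is proved in Appendix~\ref{app elliptic}.

\begin{lem}\label{elliptic}
The form $Q_\lambda$ is closable in $L^2(\B,w_\lambda d\xi)$, and the domain of its closure contains all Lipschitz sections. The associated self-adjoint operator has compact resolvent, and its eigenfunctions are smooth on $\overline\B$. Its eigenvalues $\mu_1(\lambda)\leq\mu_2(\lambda)\leq\dots$ are continuous functions of $\lambda>0$.
\end{lem}

\begin{lem}\label{crossing}
If $\lambda_0>0$ and $Q_{\lambda_0}$ is negative definite on a $j$-dimensional space of smooth sections, then $\sum_{\lambda>\lambda_0}\dim Z_\lambda\geq j$.
\end{lem}

\begin{proof}
By the min-max principle, $\mu_j(\lambda_0)<0$. By \eqref{Q}, $\mu_1(\lambda)\geq\lambda(\lambda+1)-C$, which is positive for large $\lambda$. Hence each of $\mu_1,\dots,\mu_j$ has a zero in $(\lambda_0,\infty)$. Finally, $\dim Z_\lambda$ is the number of indices $i$ with $\mu_i(\lambda)=0$.
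\end{proof}

\subsection{The limit of small growth rates}
As $\lambda\searrow0$, the measures $2\lambda w_\lambda d\xi$ converge weakly to the surface measure of $\S^2$. By \eqref{bdry} we thus have, for all smooth $f,g$,
\begin{align}\label{limit1}
 \lim_{\lambda\searrow0}2\lambda Q_\lambda(f,g)=\int_{\S^2}\langle J_\varphi f,g\rangle.
\end{align}
If $f\in Z_0$, then $-\LL_\lambda f=\lambda(\mathcal Bf+\lambda f)$, and we get the finer statement
\begin{align}\label{limit2}
 \lim_{\lambda\searrow0}Q_\lambda(f,g)=\frac12\int_{\S^2}\langle\mathcal Bf,g\rangle=:q(f,g).
\end{align}
The restriction of $q$ to $Z_0\times Z_0$ is symmetric, being a limit of symmetric forms. Let $n_-$ be the maximal dimension of a subspace of $Z_0$ on which $q$ is negative definite, and let $n_0$ be the dimension of $\{f\in Z_0:q(f,g)=0\text{ for all }g\in Z_0\}$.

The form $q$ involves the normal derivative of $V$ on $\S^2$, about which we know nothing. The point of the next lemma is that this derivative drops out.

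\begin{lem}\label{signature}
We have $n_-\geq1$ and $n_-+n_0\geq3$.
\end{lem}

\begin{proof}
For $Y=Y_{b,c}$ as in \eqref{lorentz}, Lorentz invariance gives $YV\in Z_0$. The map $(b,c)\mapsto Y_{b,c}V$ is injective, because $\varphi$ is an immersion outside a finite set. Put $\tilde q(b,c):=q(YV,YV)$ and $W:=\pd_\rho V|_{\S^2}$.

On $\S^2$ we have $Y=b^\top+c\times\omega$, where $b^\top:=b-(b\cdot\omega)\omega$, and the divergence of $Y$ along $\S^2$ is $\dv Y=-2b\cdot\omega$. Furthermore,
\begin{align*}
 [\Lambda,Y]=-b-(b\cdot\xi)\xi=-b^\top+(\dv Y)\omega\qquad\text{on }\S^2.
\end{align*}
Since $D_\Lambda(YV)=D_Y(\Lambda V)+[\Lambda,Y]V$, it follows that
\begin{align*}
 \tfrac12\mathcal B(YV)=D_YW+(\dv Y)W+\tfrac12d\varphi(c\times\omega-b^\top)\qquad\text{on }\S^2.
\end{align*}
We pair this with $d\varphi(Y)$, integrate by parts, and use that $\varphi$ is conformal. The result is
\begin{align}\label{q formula}
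 \tilde q(b,c)=-\int_{\S^2}\big\langle W,D_Y(d\varphi(Y))\big\rangle+\frac14\int_{\S^2}|d\varphi|^2\big(|c\times\omega|^2-|b^\top|^2\big).
\end{align}

Let $\mathcal J=\omega\times$ be the complex structure of $\S^2$. On $\S^2$ we have $\mathcal JY_{b,c}=Y_{c,-b}$. The substitution $(b,c)\mapsto(c,-b)$ changes the sign of the last integral in \eqref{q formula}. It also changes the sign of the first one. Indeed, with the connection $\nabla$ of $\S^2$,
\begin{align*}
 D_Y(d\varphi(Y))+D_{\mathcal JY}(d\varphi(\mathcal JY))=|Y|^2\tr Dd\varphi+d\varphi(\nabla_YY+\nabla_{\mathcal JY}\mathcal JY).
\end{align*}
The first term on the right vanishes since $\varphi$ is harmonic. The second vanishes since $Y$ is conformal, so that $\nabla_{\mathcal JY}\mathcal JY=\mathcal J^2\nabla_YY$. We have shown that
\begin{align*}
 \tilde q(c,-b)=-\tilde q(b,c).
\end{align*}
Hence the quadratic form $\tilde q$ on $\R^6$ has as many positive as negative eigenvalues. It is therefore nonpositive on a three-dimensional subspace, and this implies $n_-+n_0\geq3$.

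To obtain $n_-\geq1$, it now suffices to show that $\tilde q\neq0$. The rotation fields $Y_j=e_j\times\omega$ satisfy $\sum_jD_{Y_j}(d\varphi(Y_j))=\tr Dd\varphi=0$. Thus \eqref{q formula} gives
\begin{align*}
 \sum_{j=1}^3\tilde q(0,e_j)=\frac12\int_{\S^2}|d\varphi|^2>0.\qquad\qedhere
\end{align*}
\end{proof}

The null vectors of $q$ also have a dynamical meaning.

\begin{lem}\label{jordan}
If $Z_2=\{0\}$, then $\dim(\ker\mb L\cap\rg\mb L)=n_0$.
\end{lem}

\begin{proof}
For $\kappa\in K:=\ker J_\varphi$ consider the bounded functional
\begin{align*}
 \ell_\kappa(f,g):=\int_{\S^2}\langle g+\mathcal Bf,\kappa\rangle
\end{align*}
on $\Hil^k$. The map $\kappa\mapsto\ell_\kappa$ is injective. For smooth $(f,g)$ we have, by \eqref{bdry},
\begin{align*}
 \ell_\kappa(\mb L(f,g))=\int_{\S^2}\langle\LL_0f,\kappa\rangle=-\int_{\S^2}\langle f,J_\varphi\kappa\rangle=0.
\end{align*}
Smooth pairs form a core, so $\ell_\kappa$ vanishes on $\rg\mb L$. This range has codimension $\dim Z_0$, and hence $\dim K\leq\dim Z_0$.

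On the other hand, restriction to $\S^2$ maps $Z_0$ into $K$ by \eqref{bdry}, and it is injective by Lemma~\ref{basic}(iii). Consequently it is an isomorphism, and $\rg\mb L=\bigcap_{\kappa\in K}\ker\ell_\kappa$. If $f,g\in Z_0$ and $\kappa=g|_{\S^2}$, then $\ell_\kappa(f,0)=2q(f,g)$. Thus $(f,0)\in\ker\mb L$ belongs to $\rg\mb L$ if and only if $q(f,g)=0$ for all $g\in Z_0$.
\end{proof}

\subsection{The index bound}
We can now count instabilities.

\begin{thm}\label{index}
Let $V$ be a profile with trace $\varphi$ and with values in any closed manifold. Then
\begin{align*}
 \nu(V)\geq\ind\varphi+1.
\end{align*}
If $Z_2=\{0\}$, then also $\iota(V)\geq\ind\varphi+3$. In particular, $\iota(V)\geq5$ whenever $\ind\varphi\geq2$.
\end{thm}

\begin{proof}
Extend a basis of the negative spectral subspace of $J_\varphi$ to smooth sections over $\overline\B$, and let $E_1$ be the span of the extensions. Let $E_2\subseteq Z_0$ be a space of dimension $n_-$ on which $q$ is negative definite. By \eqref{limit1} and \eqref{limit2},
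\begin{align*}
 \lim_{\lambda\searrow0}Q_\lambda\big(\sqrt{2\lambda}f+g,\sqrt{2\lambda}f+g\big)=\int_{\S^2}\langle J_\varphi f,f\rangle+q(g,g)
\end{align*}
for $(f,g)\in E_1\times E_2$. The limit is a negative definite form on this finite-dimensional space. For small $\lambda>0$, the form $Q_\lambda$ is thus negative definite on a space of dimension $\ind\varphi+n_-$, and Lemma~\ref{crossing} gives $\nu(V)\geq\ind\varphi+n_-$. The two inequalities now follow from \eqref{counts} and Lemmas~\ref{signature} and~\ref{jordan}. For the last assertion, note that $Z_2\neq\{0\}$ already implies $\nu(V)\geq5$, by Lemma~\ref{basic}(ii).
\end{proof}

\subsection{Spherical targets}
Let $\M=\S^n$. We use the following results on a nonconstant harmonic map $\varphi:\S^2\to\S^n$. Here $\ind_S\varphi$ denotes the number of negative eigenvalues of the scalar operator $-\Delta_{\S^2}-|d\varphi|^2$.
\begin{enumerate}
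 \item[(H1)] The number $\ell=\frac1{8\pi}\int_{\S^2}|d\varphi|^2$ is an integer. If $\ell=1$, then $\varphi$ is a conformal diffeomorphism onto a great two-sphere (Calabi \cite{Cal}, Barbosa \cite{Bar}).
 \item[(H2)] If $\ell\geq2$, then $\ind_S\varphi\geq\ell+1$ (Ejiri \cite{Eji}, see also \cite{KNPP}).
 \item[(H3)] We have $\ind\varphi\geq(n-2)\ind_S\varphi$ (Karpukhin \cite{Kar}).
\end{enumerate}
Together with Theorem~\ref{index}, these facts take care of the degrees $\ell\geq2$. Degree one requires a separate argument.

\begin{prop}\label{degree one}
Let $n\geq3$ and let $V$ be a profile of degree one with $\nu(V)=4$. Then $n=3$ and $V$ is equivalent to $V_*$.
\end{prop}

\begin{proof}
By (H1), we may pass to an equivalent profile and assume that $\varphi(\omega)=(\omega,0)\in\R^3\times\R^{n-2}$. Since $\nu(V)=4$, we have $Z_\lambda=\{0\}$ for all positive $\lambda\neq1$. In particular, by Lemma~\ref{basic}(iii), an element of $Z_0$ that vanishes on $\S^2$ is zero.

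\emph{Step 1: symmetry.} Let $A\in\mathfrak{so}(n-2)$ act on the second factor of $\R^3\times\R^{n-2}$. Then $AV$ belongs to $Z_0$ and vanishes on $\S^2$, so $AV=0$. If $n\geq4$, this forces $V$ to map into $\S^2\times\{0\}$, which is impossible because $\varphi$ has topological degree one as a map into that sphere. Hence $n=3$.

Write $V=(V',V^4)$. For $c\in\R^3$, the section $Y_{0,c}V-(c\times V',0)$ also belongs to $Z_0$ and vanishes on $\S^2$, so it is zero. This means that $V$ is $SO(3)$-equivariant. Thus
\begin{align*}
 V(\rho\omega)=(\omega\sin F(\rho),\cos F(\rho))
\end{align*}
with $F\in C^\infty([0,1])$, $\sin F(0)=0$ and $\sin F(1)=1$. After a reflection in the last coordinate we may take $F(0)=0$. Eq.~\eqref{polar} becomes
\begin{align}\label{ode}
 (1-\rho^2)(\rho^2F')'=\sin2F.
\end{align}

\emph{Step 2: monotonicity.} The eigenvalue $\mu_1(\lambda)$ is positive for large $\lambda$ and has no zero in $(1,\infty)$. Hence $Q_1\geq0$. Suppose that $F'(\rho_0)=0$ for some $\rho_0\in(0,1)$. Let $f$ be equal to $\Lambda V$ for $|\xi|<\rho_0$ and to zero elsewhere. This section is Lipschitz, and integration by parts over $\{|\xi|<\rho_0\}$ gives $Q_1(f,f)=0$. It therefore lies in the kernel of the nonnegative operator associated to $Q_1$, and it is smooth by Lemma~\ref{elliptic}. Thus $F''(\rho_0)=0$, and $\sin2F(\rho_0)=0$ by \eqref{ode}. Uniqueness for Eq.~\eqref{ode} shows that $F$ is constant, a contradiction.

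So $F'$ has no zero in $(0,1)$. By \eqref{ode},
\begin{align*}
 \frac d{d\rho}\Big(\frac12\rho^2(1-\rho^2)F'^2+\cos^2F\Big)=-\rho F'^2.
\end{align*}
It follows that $\cos^2F<1$ on $(0,1]$ and hence that $|F|<\pi$. Therefore $F(1)=\frac\pi2$, and $F$ is strictly increasing.

\emph{Step 3: uniqueness.} We argue as Brezis and Oswald \cite{BO}. The functions $H_1=\frac\pi2-F$ and $H_2=\frac\pi2-2\arctan\rho$ map $[0,1)$ into $(0,\frac\pi2]$, vanish at $\rho=1$, and solve
\begin{align*}
 -(\rho^2H')'=\frac{\sin2H}{1-\rho^2}.
\end{align*}
The right-hand side is positive, so $H_i'(1)<0$, and the quotients $H_1/H_2$ and $H_2/H_1$ are smooth on $[0,1]$. Integration by parts yields
\begin{align*}
 \int_0^1\Big(\frac{\sin2H_1}{H_1}-\frac{\sin2H_2}{H_2}\Big)\frac{H_1^2-H_2^2}{1-\rho^2}\,d\rho
 =\int_0^1\rho^2(H_1^2+H_2^2)\Big(\frac{H_1'}{H_1}-\frac{H_2'}{H_2}\Big)^2d\rho\geq0.
\end{align*}
Since $H\mapsto H^{-1}\sin2H$ is strictly decreasing on $(0,\frac\pi2]$, the integrand on the left is negative wherever $H_1\neq H_2$. Thus $H_1=H_2$, that is, $V=V_*$.
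\end{proof}

We arrive at the linear version of the main result.

\begin{thm}\label{classification}
There is no profile with values in $\S^2$. Let $n\geq3$ and let $V$ be a profile with values in $\S^n$.
\begin{enumerate}[(i)]
 \item If $n=3$ and $V$ is not equivalent to $V_*$, then $\iota(V)\geq5$. If, in addition, the degree of $V$ is not two, then $\iota^+(V)\geq5$.
 \item If $n\geq4$, then $\iota^+(V)\geq5$.
\end{enumerate}
\end{thm}

\begin{proof}
A nonconstant harmonic map from $\S^2$ to itself is holomorphic or antiholomorphic, and hence not null-homotopic. By Lemma~\ref{basic}(i), it is not a trace.

Let $n\geq3$ and let $\ell$ be the degree of $V$. If $\ell=1$, then $\nu(V)\geq5$ in both cases, by Proposition~\ref{degree one}. If $\ell\geq2$, then $\ind\varphi\geq(n-2)(\ell+1)$ by (H2) and (H3). This number is at least three, and it is at least four unless $(n,\ell)=(3,2)$. The claims follow from Theorem~\ref{index} and \eqref{counts}.
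\end{proof}

For comparison, the results of \cite{WKD,DM} say that $\iota(V_*)=4$. The trace of $V_*$ has index one, so the second inequality of Theorem~\ref{index} is an equality in this case.

\section{Nonlinear instability}
In this section $\M$ is again an arbitrary closed manifold.

\subsection{Regularity of self-similar singularities}

\begin{lem}\label{regularity}
Let $(T,X)$, $U$ and $V$ be as in Definition~\ref{def sing}. Then $V$ is a profile, and $(v,\pd_\tau v)(\tau)\to(V,0)$ in $C^k(\overline\B)$ for every $k$. If the singularity has a power rate, then there is an $\eps>0$ such that, for every $k$, the difference is $O(e^{-\eps\tau})$ in $C^k(\overline\B)$.
\end{lem}

\begin{proof}
Let $\phi=\pd U$, and let $D^j\phi$ be the collection of its covariant spacetime derivatives of order $j$. We claim that
\begin{align}\label{higher}
 \|D^j\phi(t)\|_{L^2(|x-X|<T-t)}\leq C_j(T-t)^{\frac12-j}
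\end{align}
for all $j\geq0$. For $j=0$ this follows from \eqref{type I}. Assume that it holds up to order $j$. By commuting derivatives in Eq.~\eqref{wm}, we see that $D^\mu D_\mu D^j\phi$ is a sum of contractions of terms
\begin{align*}
 (\nabla^{r-3}R)(D^{j_1}\phi,\dots,D^{j_r}\phi),\qquad r\geq3,\quad j_1+\dots+j_r=j+3-r.
\end{align*}
The commutators $[D_0,D_i]D^j\phi$, which occur in the energy identity, are of the same form.

Rescale the ball $\{|x-X|<T-t\}$ to unit size. Then $\phi$ is bounded in $L^\infty$ and $D^i\phi$ is bounded in $L^2$ for $i\leq j$. By the inequalities of Kato and Sobolev, $D^i\phi$ is bounded in $L^6$ for $i\leq j-1$ and in $L^\infty$ for $i\leq j-2$. Since $j_1+\dots+j_r\leq j$, each of the above terms is bounded in $L^2$. In the original variables, its $L^2$ norm is thus $O((T-t)^{-\frac32-j})$. The energy inequality in $\mathcal C_{T,X}$ now gives
\begin{align*}
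 \|D^{j+1}\phi(t)\|_{L^2(|x-X|<T-t)}\lesssim1+\int_0^t(T-s)^{-\frac32-j}\,ds\lesssim(T-t)^{-\frac12-j}.
\end{align*}
This proves \eqref{higher}.

It follows that all derivatives of $v$ are bounded on $[0,\infty)\times\overline\B$. Hence $V$ is smooth. On the cylinders $[\tau,\tau+1]\times\overline\B$ we interpolate between the $L^2$ norm of $v-V$ and a sufficiently high Sobolev norm. This bounds each $C^k$ norm of $v-V$ by a multiple of the square root of its $L^2$ norm, which gives the claimed convergence. Finally, we pass to the limit in Eq.~\eqref{sim}.
\end{proof}

\subsection{Evolution near a profile}
Fix a profile $V$, an integer $k\geq k_0(V)$ and a number $\eps\geq0$. For small $\delta>0$, let $\W_{\eps,\delta}\subseteq\Hil^k$ be the closure of the set of initial values $\mb u(0)$ of those smooth solutions of Eq.~\eqref{first order} that satisfy
\begin{align}\label{W}
 \|\mb u(\tau)-\mb e\|_k\leq\delta e^{-\eps\tau}\qquad\text{for all }\tau\geq0
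\end{align}
with some smooth stationary solution $\mb e$ such that $\|\mb e\|_k\leq\delta$. The solution $\mb e$ may depend on $\mb u$, and we assume nothing about the structure of the set of stationary solutions. Define a linear map $\boldsymbol\pi$ on $\Hil^k$ as follows.
\begin{itemize}
 \item If $\eps=0$, then $\boldsymbol\pi:=\mb P^+$. Its rank is $\iota^+(V)$.
 \item If $\eps>0$, then $\boldsymbol\pi$ is $\mb P$ followed by the quotient map onto $\rg\mb P/\ker\mb L$. Its rank is $\iota(V)$.
\end{itemize}

\begin{lem}\label{cone}
There is a constant $C$ such that, for all sufficiently small $\delta$,
\begin{align*}
 \|\boldsymbol\pi(\mb f-\mb f')\|\leq C\delta\|\mb f-\mb f'\|_k\qquad\text{for all }\mb f,\mb f'\in\W_{\eps,\delta}.
\end{align*}
\end{lem}

\begin{proof}
It suffices to treat the initial values of two solutions $\mb u,\mb u'$ that satisfy \eqref{W} with stationary solutions $\mb e,\mb e'$. Implicit constants do not depend on $\delta$. On the finite-dimensional space $\rg\mb P$, the operator $\mb S(\tau)$ is defined for all real $\tau$.

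\emph{The case $\eps=0$.} The difference $\mb w=\mb u-\mb u'$ solves $\pd_\tau\mb w=\mb L\mb w+\mb h$ with $\|\mb h\|_k\lesssim\delta\|\mb w\|_k$. For a small $\gamma>0$ and all $\tau\geq0$ we have
\begin{align*}
 \|\mb S(\tau)(\mb I-\mb P^+)\|\lesssim e^{\gamma\tau/2},\qquad\|\mb S(-\tau)\mb P^+\|\lesssim e^{-2\gamma\tau}.
\end{align*}
Since $\mb w$ is bounded, Duhamel's formula can be written as
\begin{align}\label{duhamel}
 \mb w(\tau)=\mb S(\tau)(\mb I-\mb P^+)\mb w(0)+\int_0^\tau\mb S(\tau-s)(\mb I-\mb P^+)\mb h(s)\,ds-\int_\tau^\infty\mb S(\tau-s)\mb P^+\mb h(s)\,ds.
\end{align}
With $M:=\sup_\tau e^{-\gamma\tau}\|\mb w(\tau)\|_k$, this gives $M\lesssim\|\mb w(0)\|_k+\delta M$ and $\|\mb P^+\mb w(0)\|_k\lesssim\delta M$. The claim follows.

\emph{The case $\eps>0$.} Decreasing $\eps$ enlarges $\W_{\eps,\delta}$, so we may assume that $\eps<\eps_0$. Put $\mb d=\mb e-\mb e'$ and $\mb w=\mb u-\mb u'-\mb d$. Then $\pd_\tau\mb w=\mb L\mb w+\mb h$, where
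\begin{align*}
 \mb h=[\mb N(\mb u)-\mb N(\mb e)]-[\mb N(\mb u')-\mb N(\mb e')].
\end{align*}
Writing each bracket as an integral of $\mb N'$ along a segment, we find that
\begin{align*}
 \|\mb h(\tau)\|_k\lesssim\delta\|\mb w(\tau)\|_k+\delta e^{-\eps\tau}\|\mb d\|_k.
\end{align*}
Now $\mb w$ decays exponentially, whereas $\|\mb S(-\tau)\mb P\|$ grows at most polynomially. Hence \eqref{duhamel} holds with $\mb P$ in place of $\mb P^+$. With $M:=\sup_\tau e^{\eps\tau}\|\mb w(\tau)\|_k+\|\mb d\|_k$ and $\mb s:=(\mb I-\mb P)\mb w(0)$, we obtain
\begin{align*}
 M\lesssim\|\mb s\|_k+\|\mb d\|_k+\delta M,\qquad\|\mb P\mb w(0)\|_k\lesssim\delta M.
\end{align*}
Furthermore, $\|\mb L\mb d\|_k=\|\mb N(\mb e)-\mb N(\mb e')\|_k\lesssim\delta M$. As $\mb L$ has closed range, there is a $\mb d_0\in\ker\mb L$ with $\|\mb d-\mb d_0\|_k\lesssim\delta M$. Altogether,
\begin{align*}
 \mb u(0)-\mb u'(0)=\mb s+\mb d_0+\mb r,\qquad\|\mb r\|_k\lesssim\delta M\lesssim\delta(\|\mb s\|_k+\|\mb d_0\|_k)\lesssim\delta\|\mb s+\mb d_0\|_k,
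\end{align*}
where the last step uses $\mb P(\mb s+\mb d_0)=\mb d_0$. For small $\delta$ this implies $\|\mb r\|_k\lesssim\delta\|\mb u(0)-\mb u'(0)\|_k$. Since $\boldsymbol\pi$ annihilates $\mb s$ and $\mb d_0$, the proof is complete.
\end{proof}

\subsection{Variation of the initial data}
We keep $V$, $k$ and $\eps$ fixed and let $j\in\N$. For $p\in\X$ and $z=(T,X)\in(0,\infty)\times\R^3$, let $v_{p,z}$ be the wave map with data $p$, written in the similarity coordinates centered at $z$. Let $\mathcal O_j$ be the set of all $(p,z)$ such that $v_{p,z}$ is smooth on $[0,j]\times\overline\B$ and the distance from $v_{p,z}(j,\xi)$ to $V(\xi)$ is less than the injectivity radius of $\M$ for all $\xi\in\overline\B$. For such $(p,z)$ we write $v_{p,z}=\exp_Vu$ near $\tau=j$ and set
\begin{align*}
 \mb U_j(p,z):=(u,\pd_\tau u)|_{\tau=j}\in\Hil^k.
\end{align*}
Viewed in $\R^m$, Eq.~\eqref{sim} is a semilinear evolution equation on $H^k(\B)\times H^{k-1}(\B)$ with a smooth nonlinearity. It does not involve $p=(p_1,p_2)$ or $z$. These enter only through the initial condition
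\begin{align*}
 (v,\pd_\tau v+\Lambda v)(0,\xi)=(p_1(X+T\xi),\,Tp_2(X+T\xi)).
\end{align*}
By smooth dependence on the initial value and persistence of regularity, $\mathcal O_j$ is open, $\mb U_j$ is continuous, and $\mb U_j$ is smooth along smooth finite-dimensional families.

\begin{prop}\label{meager}
Suppose that $\boldsymbol\pi$ has rank at least five. Then there is a $\delta>0$ such that, for every $j\in\N$, the set
\begin{align*}
 \mathcal E_j:=\{p\in\X:\text{there is a }z\text{ with }(p,z)\in\mathcal O_j\text{ and }\mb U_j(p,z)\in\W_{\eps,\delta}\}
\end{align*}
is meager in $\X$.
\end{prop}

\begin{proof}
Choose smooth pairs $\mb g_1,\dots,\mb g_5$ whose images under $\boldsymbol\pi$ are linearly independent, and put $\mb g(\theta):=\sum_i\theta_i\mb g_i$ for $\theta\in\R^5$. There is an $\eta>0$ with $\|\boldsymbol\pi\mb g(\theta)\|\geq3\eta\|\mb g(\theta)\|_k$ for all $\theta$. We fix $\delta$ so small that Lemma~\ref{cone} applies with $C\delta\leq\eta$.

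Let $(p_0,z_0)\in\mathcal O_j$. We will construct a closed neighborhood $\mathcal U\times\mathcal K\subseteq\mathcal O_j$ of $(p_0,z_0)$, with $\mathcal K$ a compact ball in $\R^4$, such that
\begin{align*}
 \mathcal E:=\{p\in\mathcal U:\mb U_j(p,z)\in\W_{\eps,\delta}\text{ for some }z\in\mathcal K\}
\end{align*}
has empty interior. This suffices, because $\mathcal E$ is closed and countably many such neighborhoods cover $\mathcal O_j$.

\emph{Step 1: a five-parameter family of data.} Let $U_0$ be the wave map with data $p_0$ on the truncated cone that corresponds to $z_0$ and $0\leq\tau\leq j$. Through the differential of our chart, each $\mb g_i$ defines smooth Cauchy data on the top of this cone for the linearization of Eq.~\eqref{wm} at $U_0$. In a frame of $U_0^*T\M$, the linearization is a system of wave equations with smooth coefficients. We extend the coefficients and the Cauchy data smoothly to all $x\in\R^3$ and solve backward to $t=0$. The resulting data on the base of the cone are an infinitesimal variation of $p_0$. We extend it to a compactly supported map $\dot p_i\in C^\infty(\R^3,\R^{2m})$ that is tangent to $T\M\subseteq\R^{2m}$ along $p_0$.

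Let $\Pi$ be a smooth retraction from a neighborhood of $T\M$ in $\R^{2m}$ onto $T\M$. For $p$ near $p_0$ and small $\theta\in\R^5$, put
\begin{align*}
 p^\theta:=\Pi\Big(p+\sum_{i=1}^5\theta_i\dot p_i\Big)\in\X.
\end{align*}
The derivatives of $\mb U_j(p^\theta,z)$ with respect to $\theta$ and $z$ are continuous in $(p,\theta,z)$. By construction, $\pd_{\theta_i}\mb U_j(p^\theta,z)=\mb g_i$ at $(p_0,0,z_0)$. We can therefore choose $\mathcal U$, $\mathcal K$ and $r>0$ such that
\begin{align*}
 \mb U_j(p^\theta,z)-\mb U_j(p^{\theta'},z')=\mb g(\theta-\theta')+\mb r,\qquad
 (\eta+\|\boldsymbol\pi\|)\|\mb r\|_k\leq\eta\|\mb g(\theta-\theta')\|_k+C|z-z'|
\end{align*}
for all $p\in\mathcal U$, $z,z'\in\mathcal K$ and $|\theta|,|\theta'|\leq r$.

\emph{Step 2: counting parameters.} Fix $p\in\mathcal U$, and suppose that $\mb U_j(p^\theta,z)$ and $\mb U_j(p^{\theta'},z')$ both belong to $\W_{\eps,\delta}$. Lemma~\ref{cone} gives
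\begin{align*}
 3\eta\|\mb g(\theta-\theta')\|_k\leq\eta\|\mb g(\theta-\theta')\|_k+(\eta+\|\boldsymbol\pi\|)\|\mb r\|_k\leq2\eta\|\mb g(\theta-\theta')\|_k+C|z-z'|.
\end{align*}
Thus $|\theta-\theta'|\lesssim|z-z'|$. It follows that $\{|\theta|\leq r:p^\theta\in\mathcal E\}$ is contained in a Lipschitz image of a subset of $\R^4$, and so it has measure zero in $\R^5$. Since $p^\theta\to p$ as $\theta\to0$, the point $p$ is not interior to $\mathcal E$.
\end{proof}

\subsection{Proof of the main results}

\begin{prop}\label{generic}
For every closed $\M$ there is a residual set $\mathcal G\subseteq\X$ such that the profile $V$ of every self-similar singularity of every $p\in\mathcal G$ satisfies $\iota^+(V)=4$. If the singularity has a power rate, then also $\iota(V)=4$.
\end{prop}

\begin{proof}
Let $\eps\in\{0,1,\frac12,\frac13,\dots\}$. If $\eps=0$, let $\mathcal V_\eps$ be the set of profiles with $\iota^+\geq5$. Otherwise let it be the set of profiles with $\iota\geq5$. For $V\in\mathcal V_\eps$ we take $k=k_0(V)$ and the number $\delta$ from Proposition~\ref{meager}. The maps $\exp_Vf$ with $\|(f,0)\|_k<\delta$ form a neighborhood of $V$ in $C^\infty(\overline\B,\M)$. This space is second countable, so countably many of these neighborhoods cover $\mathcal V_\eps$. Let $\mathcal G$ be the complement of the union of the sets $\mathcal E_j$, taken over all $\eps$, over the centers of these countably many neighborhoods, and over $j\in\N$. By Proposition~\ref{meager}, $\mathcal G$ is residual.

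Let $z$ be a self-similar singularity of some $p\in\X$, with profile $V'$. Suppose that $\iota^+(V')\geq5$, or that $z$ has a power rate and $\iota(V')\geq5$. In the first case take $\eps=0$. In the second, take $\eps>0$ from our list and smaller than the rate in Lemma~\ref{regularity}. Then $V'=\exp_Vf$ lies in one of the selected neighborhoods. Lemma~\ref{regularity} shows that, for large $j$, the solution of Eq.~\eqref{first order} with initial value $\mb U_j(p,z)$ satisfies \eqref{W} with $\mb e=(f,0)$. Hence $p\in\mathcal E_j$, and $p\notin\mathcal G$. Since $\iota\geq\iota^+\geq4$ for every profile, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{general}]
Take $\mathcal G$ from Proposition~\ref{generic}. Theorem~\ref{main} then follows from Theorem~\ref{classification}. Theorem~\ref{general} follows from Lemma~\ref{basic}(i), Theorem~\ref{index} and \eqref{counts}.
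\end{proof}

\appendix
\section{A degenerate elliptic operator}\label{app elliptic}

\begin{proof}[Proof of Lemma~\ref{elliptic}]
We expand in orthogonal polynomials. Write $L^2_\lambda:=L^2(\B,w_\lambda d\xi)$, with norm $\|\cdot\|$. All constants are locally uniform in $\lambda>0$. The scalar operator
\begin{align*}
 A_\lambda:=-a^{ij}\pd_i\pd_j+2(\lambda+1)\Lambda
\end{align*}
is symmetric in $L^2_\lambda$ on smooth functions. It multiplies a polynomial of degree $\ell$ by $\ell(\ell+2\lambda+1)$, up to terms of lower degree. Hence it has this eigenvalue on the space $\mathcal P_\ell$ of polynomials of degree at most $\ell$ that are orthogonal to all polynomials of degree less than $\ell$. For $s\geq0$ let
\begin{align*}
 \Y^s:=\Big\{f=\sum_\ell f_\ell:\ f_\ell\in\mathcal P_\ell,\ \sum_\ell(1+\ell)^{2s}\|f_\ell\|^2<\infty\Big\}.
\end{align*}
We need three properties of these spaces.
\begin{enumerate}[(a)]
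 \item \emph{Multiplication by $h\in C^\infty(\overline\B)$ is bounded on $\Y^s$.} Multiplication by a polynomial $P$ of degree $r$ is symmetric, so it maps $\mathcal P_\ell$ into the sum of the $\mathcal P_{\ell'}$ with $|\ell-\ell'|\leq r$. Its norm on $\Y^s$ is therefore $\lesssim(1+r)^{s+1}\|P\|_{L^\infty(\B)}$. By Jackson's theorem, $h=\sum_iP_i$, where $P_i$ has degree at most $2^i$ and $\|P_i\|_{L^\infty(\B)}=O(2^{-iN})$ for every $N$.
 \item \emph{The operators $K^j:=a^{ij}\pd_i$ are bounded from $\Y^{s+1}$ to $\Y^s$.} Both $K^j$ and its formal adjoint $-K^j+2(\lambda+1)\xi^j$ raise the degree by at most one. Thus $K^j$ maps $\mathcal P_\ell$ into $\mathcal P_{\ell-1}+\mathcal P_\ell+\mathcal P_{\ell+1}$. Moreover, $\|K^jf\|^2\leq(A_\lambda f|f)_{L^2_\lambda}$, because $0\leq(a^{ij})\leq1$.
 \item \emph{For each $r$, $\Y^s$ embeds into $C^r(\overline\B)$ if $s$ is large.} A polynomial $P$ of degree $\ell$ satisfies Markov's inequality $\|\nabla P\|_{L^\infty(\B)}\lesssim\ell^2\|P\|_{L^\infty(\B)}$. Hence $|P|\geq\frac12\|P\|_{L^\infty(\B)}$ on some ball in $\B$ of radius $\gtrsim(1+\ell)^{-2}$. It follows that $\|P\|_{C^r(\overline\B)}\lesssim(1+\ell)^{C_r}\|P\|$.
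\end{enumerate}
In our frame, $\LL_\lambda=-A_\lambda+M_jK^j+M$ with smooth matrices $M_j$ and $M$. By (a) and (b), the form $Q_\lambda(f,f)+C\|f\|^2$ is equivalent to the square of the $\Y^1$ norm if $C$ is large. Thus the closure of $Q_\lambda$ has the domain $\Y^1$. This space embeds compactly into $L^2_\lambda$, and it contains the Lipschitz sections, as one sees by extending and mollifying them. If an eigenfunction $f$ belongs to $\Y^s$ with $s\geq1$, then $A_\lambda f\in\Y^{s-1}$ and hence $f\in\Y^{s+1}$. By (c), $f$ is smooth. Its $C^r$ norms are bounded in terms of $\|f\|$ and the size of the eigenvalue.

The min-max principle, applied with smooth sections, shows that each $\mu_j$ is upper semicontinuous. Now let $\lambda_i\to\lambda>0$. Orthonormal eigenfunctions for $\mu_1(\lambda_i),\dots,\mu_j(\lambda_i)$ are bounded in $C^3(\overline\B)$. Along a subsequence on which $\mu_j(\lambda_i)$ tends to its lower limit, they converge in $C^2(\overline\B)$ to $j$ orthonormal eigenfunctions for the parameter $\lambda$. Hence $\mu_j(\lambda)\leq\liminf_i\mu_j(\lambda_i)$.
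\end{proof}

\section{Profiles with a prescribed trace}

\begin{proof}[Proof of Theorem~\ref{existence}]
Put $y:=\sqrt{1-|\xi|^2}$. With the inverse metric $y^2a^{ij}$, the ball $\B$ is the Klein model of hyperbolic space $\Hyp^3$. We have $y=1/\cosh s$, where $s$ is the distance from the origin, and the Laplacian is $y^2(a^{ij}\pd_i\pd_j-2\Lambda)$. The profile equation is thus the harmonic map equation on $\Hyp^3$. In this proof, $\nabla$, $\Delta$ and all integrals refer to the hyperbolic metric. We use the Poincar\'e inequality $\int|u|^2\leq\int|\nabla u|^2$ and the identity
\begin{align}\label{conj}
 -\Delta(y^\beta f)=\beta(2-\beta)y^\beta f+y^{\beta+2}\big(A_\beta+\beta(\beta+1)\big)f.
\end{align}

\emph{Step 1: minimization.} By Eq.~\eqref{polar}, $\Phi(\xi):=\varphi(\xi/|\xi|)$ is a weakly harmonic map in $H^1_{\mathrm{loc}}(\Hyp^3)$, and $|\nabla\Phi|\lesssim y/|\xi|$. We minimize
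\begin{align*}
 \int\big(|\nabla u|^2-|\nabla\Phi|^2|u|^2\big)
\end{align*}
over all $u\in H^1(\Hyp^3,\R^{n+1})$ with $|\Phi+u|=1$. Here $|u|\leq2$, and $|\nabla\Phi|^2$ is locally integrable and tends to zero at infinity. The functional is therefore coercive and weakly lower semicontinuous, and a minimizer $u$ exists. Put $V:=\Phi+u$.

Since $-\Delta\Phi=|\nabla\Phi|^2\Phi$ and $2\Phi\cdot u=-|u|^2$, a compactly supported modification changes our functional by the same amount as the Dirichlet energy of $V$. Thus $V$ is locally energy minimizing. Minimizing maps from a three-dimensional domain into $\S^n$, $n\geq3$, are smooth by a theorem of Schoen and Uhlenbeck \cite{SU2}. The energy of $V$ on unit balls tends to zero at infinity. By the small energy regularity theorem \cite{SU1}, so does $|\nabla V|$, and hence so do $|\nabla u|$ and $|u|$. The harmonic map equation reads
\begin{align}\label{u eq}
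 -\Delta u=|\nabla\Phi|^2u+\big(2\nabla\Phi\cdot\nabla u+|\nabla u|^2\big)V.
\end{align}

\emph{Step 2: decay.} By \eqref{u eq}, $|\Delta u|=o(|u|+|\nabla u|)$ at infinity. For $\psi=\frac12\min\{s,j\}$ we have
\begin{align*}
 \int|\nabla(e^\psi u)|^2=\int|\nabla\psi|^2e^{2\psi}|u|^2-\int e^{2\psi}u\cdot\Delta u\leq\frac12\int|\nabla(e^\psi u)|^2+C,
\end{align*}
with $C$ independent of $j$. Thus $e^{s/2}u\in L^2$, and interior elliptic estimates give $|u|+|\nabla u|\lesssim y^{1/2}$.

If $|u|+|\nabla u|\lesssim y^\beta$, then $|\Delta u|\lesssim y^{\min\{2\beta,\beta+1\}}$ near infinity. By \eqref{conj}, for small $y$ we have
\begin{align*}
 -\Delta y\geq y,\qquad-\Delta y^{3/2}\geq\tfrac34y^{3/2},\qquad-\Delta(y^2-y^{5/2})\geq y^{5/2}.
\end{align*}
We apply the maximum principle to the components of $u$ with these three barriers in turn, each time followed by the interior gradient estimate. This raises $\beta$ from $\frac12$ to $1$, then to $\frac32$, and finally to $2$. Hence $h:=y^{-2}u$ and $\nabla h$ are bounded near infinity.

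\emph{Step 3: regularity at the boundary.} We regard functions of $\xi$ as $O(4)$-invariant functions on $\S^6=\{(\xi,\zeta)\in\R^3\times\R^4:|\zeta|=y\}$. Then $A_2=-\Delta_{\S^6}$, and $a(f,g):=a^{ij}\pd_if\cdot\pd_jg$ is the inner product of the gradients on $\S^6$. By \eqref{conj} and \eqref{u eq},
\begin{align*}
 (6-\Delta_{\S^6})h=a(\Phi,\Phi)h+\Big[2a(\Phi,h)+y^2a(h,h)+2h\cdot a(y^2,h)+4|\xi|^2|h|^2\Big](\Phi+y^2h)
\end{align*}
for small $y>0$. The coefficients are smooth across $\{\zeta=0\}$. By Step 2, $h$ is bounded and $a(h,h)^{1/2}\lesssim1/y$. Since $\{\zeta=0\}$ has codimension four, $h$ belongs to $H^1$ and solves the equation weakly across this set. The right-hand side is $O(1+a(h,h)^{1/2})$. The $L^p$ estimates therefore give $h\in C^{1,\alpha}$, and then $h$ is smooth by the Schauder estimates. By Whitney's theorem on even functions, $h$ is a smooth function of $\xi/|\xi|$ and $|\zeta|^2=1-|\xi|^2$. Thus $V=\Phi+(1-|\xi|^2)h$ is smooth on $\overline\B$ and has the trace $\varphi$.
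\end{proof}

\end{document}
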